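# Exponential quantum Fermi acceleration by small smooth periodic driving

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct an arbitrarily small, smooth, time-periodic motion of a rectangular box under which the energy of a quantum particle grows exponentially for all time. This happens for an open dense set of initial states, and the Floquet operator has absolutely continuous spectrum. The same holds on the two-torus for a smooth periodic family of metrics arbitrarily close to the standard one. The driving is a closed two-control loop that climbs the spectrum through eigenvalue crossings, following an idea of Boscain, Chittaro, Mason and Sigalotti.

## 1. Introduction

Consider a quantum particle in a bounded moving domain:
$$i\partial_t\psi=-\Delta\psi\ \text{ in }\Omega(t),\qquad \psi=0\ \text{ on }\partial\Omega(t).\tag{1}$$
The quantum Fermi acceleration problem asks whether a smooth periodic motion can drive the energy to infinity, and how fast. The energy estimate allows at most exponential growth [DJT2]. The same question arises on a closed manifold with a time-periodic metric:
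$$i\partial_t\psi=-\Delta_{g(t)}\psi .\tag{2}$$

### Previous results

* Turaev [T] proposed that iterating an adiabatic permutation of eigenstates gives exponential growth. Duca, Joly and Turaev realized such permutations approximately on finitely many modes [DJT1, DJT2]. They gave heuristic and numerical evidence of exponential acceleration in a periodically deformed rectangle. Their motion must be slowed down according to the modes followed, so it gives no conclusion as $t\to\infty$ for a fixed periodic motion.
* On an interval with a resonant, *piecewise linear* wall motion, the energy can grow quadratically and the Floquet spectrum can be absolutely continuous [S, DZ].
* For *smooth* driving on the circle, Sobolev norms are $O(t^\varepsilon)$ for every $\varepsilon>0$, even if the leading coefficient varies [Mo]. Smoothly driven systems with growing spectral gaps have no absolutely continuous Floquet spectrum under the hypotheses of [H, MR].
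* On flat tori of any dimension, the $t^\varepsilon$ bound holds for smooth potentials [B2, BM]. Bambusi, Langella and Montalto extended it to pseudodifferential perturbations of every order less than two [BLM]. Bourgain's example in [B1] has logarithmic growth.
* Faster growth under smooth periodic forcing is known for harmonic oscillators and other operators with equally spaced spectrum; see [Ma, LLZ, LMR].

To my knowledge, not even power-law growth was known for (1) or (2) with smooth periodic driving.

### Results

Let $\mathrm{Rot}_\varphi$ be the rotation by $\varphi$, and put
$$\Omega(t)=\mathrm{Rot}_{\varphi(t)}\big((0,\pi a(t))\times(0,\pi)\big).$$
Let $\mathcal F$ be the Floquet operator, that is, the propagator over one period. Let $e_k$, $k\in\mathbb N^2$, be the normalized sine eigenfunctions of $\Omega(0)$.

**Theorem 1.** *Let $a_*,T>0$. Every $C^\infty$ neighbourhood of the constant pair $(a_*,0)$ contains a smooth $T$-periodic pair $(a,\varphi)$ for which the following hold, with some $K>1$ and $\nu,C>0$.*

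1. *If $|k_1-\nu k_2|\le k_2^{1/10}$, then for every $n\ge0$ the state $\mathcal F^ne_k$ is within $C|k|^{-1/210}$ in $L^2$ of*
$$\operatorname{span}\{e_l:\ |l-K^nk|\le CK^n|k|^{1/10}\}.$$
2. *$\mathcal F$ has a reducing subspace $\mathcal H_+$ on which it is a bilateral shift of infinite multiplicity. In particular, its absolutely continuous spectrum is the whole unit circle.*
3. *If $\psi(0)$ is not orthogonal to $\mathcal H_+$, then for every $s>0$ there is $c_s>0$ such that*
$$\|\psi(t)\|_{H^s}\ge c_sK^{st/T}\qquad\text{for all }t\ge0 .$$

The data in part 3 form an open dense subset of $L^2$, and also of $C_c^\infty(\Omega(0))$.

**Theorem 2.** *Let $T>0$ and $\mathbb T=\mathbb R/2\pi\mathbb Z$. Arbitrarily $C^\infty$-close to the standard metric of $\mathbb T^2$ there is a smooth $T$-periodic family of flat metrics $g(t)$, with volume forms proportional to $dx$, for which (2) satisfies conclusions 1–3. Here $e_k=e^{ik\cdot x}/2\pi$.*

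Thus the $t^\varepsilon$ theorem of [BLM] fails at order two, even for small perturbations, and that of [Mo] fails in dimension two. Taking products with a fixed box or torus gives conclusions 2 and 3 in every dimension at least two. The driving is specially designed, and nothing is claimed about generic or analytic driving.

### The idea

Boscain, Chittaro, Mason and Sigalotti [BCMS] showed that with two controls a *closed* path can climb the spectrum. The path passes through conical eigenvalue intersections along non-mixing curves, on which the crossing states do not couple. It returns along a route that avoids the intersections.

Our two controls are $a$ and $\dot\varphi$. The axis $\dot\varphi=0$ is non-mixing. On it the levels $k$ and $k+(q,-p)$ cross, and for $p,q$ odd the rotation splits this crossing linearly. Our loop changes $a$ alternately on and off this axis.

There is no slowness parameter. High energy takes its place, and the errors in successive periods form a geometric series. We cannot follow individual levels, so we prove an adiabatic theorem for a growing band of levels that crosses a separatrix (Lemma 4).

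The classical rotating rectangle was studied by Itin, Neishtadt and Vasiliev [INV, IN]. The piecewise quadratic resonant potential and capture into resonance appear there. So does the observation that unbounded acceleration needs two resonances.

## 2. The driving

We treat the box and the torus together. Write $D=-i\partial$.

### 2.1. The box on a fixed domain

For $x\in Q=(0,\pi)^2$ put
$$u(t,x)=\sqrt a\,e^{-ia\dot ax_1^2/4}\,\psi\big(t,\mathrm{Rot}_\varphi(ax_1,x_2)\big).$$
Then (1) becomes $i\partial_tu=H(t)u$, where $B=a\dot\varphi$ and
$$\begin{aligned}H&=a^{-2}\big(D_1+\tfrac12Bx_2\big)^2+\big(D_2-\tfrac12Bx_1\big)^2+V,\\ V&=\tfrac14\big[a\ddot ax_1^2+2\dot a\dot\varphi x_1x_2-\dot\varphi^2(a^2x_1^2+x_2^2)\big].\end{aligned}\tag{3}$$
This is a smooth self-adjoint family with domain $H^2\cap H^1_0(Q)$, so it has a unitary propagator. Differentiating $\langle u,Hu\rangle$ shows that the propagator is bounded on $H^1_0$ over bounded time intervals.

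### 2.2. Resonant coordinates

Let $p,q$ be coprime positive odd integers, and let $\varsigma=\pm1$. Choose integers $p',q'$ with $pp'+qq'=1$. Then
$$\theta=qx_1-px_2-\varsigma\pi/2,\qquad z=p'x_1+q'x_2$$
are coordinates on $\mathbb T^2$. Put $\omega=p/q$ and $\nu=a^2\omega$, and define
$$M=pD_1+qD_2=D_z,\qquad \Pi=\frac{D_1-\nu D_2}{p\nu+q}=D_\theta-\alpha M,\qquad \alpha=\frac{\nu q'-p'}{p\nu+q}.$$
With $c=p^2+q^2/a^2$ and $d=(a^2p^2+q^2)^{-1}$, a direct computation gives
$$a^{-2}D_1^2+D_2^2=c\,\Pi^2+d\,M^2,\qquad D_2=\frac{M}{p\nu+q}-p\,\Pi .\tag{4}$$

For the box, define $W$ on $\mathbb T$ by
$$W(\theta)=\theta^2\quad(|\theta|\le\pi/2),\qquad W(\theta)=\tfrac{\pi^2}2-(\theta-\pi)^2\quad(|\theta-\pi|\le\pi/2).$$
For the torus, convolve this function with an even mollifier supported in $[-\frac12,\frac12]$ and subtract the value at $0$.

In both cases $W$ is even, $C^{1,1}$ and piecewise smooth. With $W_*=\max W$, it satisfies
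$$W'>0\text{ on }(0,\pi),\qquad W(\theta)=\theta^2\text{ for }|\theta|\le1,\qquad W(\theta+\pi)=W_*-W(\theta).$$
Put $W_0=W-W_*/2$, which has mean zero.

### 2.3. Stages

A period consists of six stages of length $\tau=T/6$. Fix two smooth functions on $[0,\tau]$:

* $\mathsf n$ takes values in $[0,1]$, equals $0$ near $0$, and equals $1$ near $\tau$;
* $\mathsf b$ is positive on $(0,\tau)$, equals $e^{-1/t}$ near $0$, and equals $e^{-1/(\tau-t)}$ near $\tau$.

In a **free stage**, $\varphi=0$ and $a$ moves between two values with profile $\mathsf n$.

A **locked stage** is specified by $(p,q)$, a sign $\varsigma$, an amplitude $b_0>0$ and numbers $\nu_\pm>0$. We set
$$\nu(t)=\nu_-+(\nu_+-\nu_-)\mathsf n(t),\qquad a=\sqrt{\nu/\omega},\qquad b=b_0\mathsf b(t),$$
$$a\dot\varphi=\varsigma\pi pq\,\frac{cb}{2d}\quad\text{(box)},\qquad \dot\varphi=\varsigma cb\quad\text{(torus)}.\tag{5}$$
We require
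$$|\theta_0(t)|\le\tfrac14,\qquad\text{where }\ \theta_0=-\frac{\dot\alpha}{2cb}.\tag{6}$$
Since $\dot\alpha$ is compactly supported in $(0,\tau)$, this holds when $|\nu_+-\nu_-|$ is small enough. The model Hamiltonian of a locked stage is
$$H_0(t)=dM^2+c\big(\Pi^2+bMW_0(\theta)\big).\tag{7}$$

On the torus, $\varphi$ is the amplitude of an area-preserving shear. We define
$$\Phi_t(x)=x+\varphi(t)\,W_0(qx_1-px_2-\pi/2)\,(p,q),\qquad g(t)=\Phi_t^*(a^2dx_1^2+dx_2^2).$$
With $\psi=u\circ\Phi_t$, equation (2) becomes exactly $i\partial_tu=H_0u$ in a locked stage. In a free stage $\Phi_t$ is the identity.

### 2.4. The loop

Take $\omega_1=1$ and $\omega_2=(q+2)/q$ with $q$ odd. Take $\nu_2>\nu_1=a_*^2$, where $a_*=1$ for the torus. The stages are:

1. locked at $\omega_1$, from $\nu_1$ to $\nu_2$, with sign $+$ and amplitude $b_0$;
2. locked at $\omega_1$, with $\nu\equiv\nu_2$ and sign $-$;
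3. free, from $a=\sqrt{\nu_2/\omega_1}$ to $a=\sqrt{\nu_2/\omega_2}$;
4. locked at $\omega_2$, from $\nu_2$ to $\nu_1$, with sign $+$ and amplitude $b_0$;
5. locked at $\omega_2$, with $\nu\equiv\nu_1$ and sign $-$;
6. free, from $a=\sqrt{\nu_1/\omega_2}$ back to $a_*$.

The amplitudes in stages 2 and 5 are chosen to return $\varphi$ to $0$. They tend to $b_0$ as $\nu_2\to\nu_1$.

The resulting driving is smooth and periodic. Choose first $q$ large, then $b_0$ small, and then $\nu_2-\nu_1$ small. This gives (6) and makes the driving as small as we wish in $C^\infty$. The driving is now fixed, and constants may depend on it.

### 2.5. The effect of one stage

For $S\subset\mathbb N^2$, let $\mathbf 1_S$ be the orthogonal projection onto the modes $e_k$ with $k\in S$, in the fixed coordinates $x$. Put
$$S(\nu,\lambda,\ell,J)=\{k:\ |k_2-\lambda|\le\ell,\ |k_1-\nu k_2|\le J\}.$$

**Proposition 3.** *Fix $0<\varepsilon\le\frac14$ and $C_0\geq1$. Let $\lambda$ be large, $\ell\le\lambda/2$, and $C_0^{-1}\le J\lambda^{-1/10}\le C_0$. The propagator $U$ of a stage satisfies*
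$$\|(1-\mathbf 1_{S'})U\mathbf 1_S\|\le C\lambda^{-1/210}$$
*for the following sets.*

* *Free stage: $S'=S=S(\nu_i,\lambda,\ell,J)$, with $i=1$ or $2$.*
* *Locked stage: $S=S(\nu_-,\lambda,\ell,J)$ and*
$$S'=S\big(\nu_+,\,G\lambda,\,G\ell+CJ,\,(1+\varepsilon)J/G\big),\qquad G=\frac{1+\omega\nu_-}{1+\omega\nu_+}.$$

We deduce the theorems first, and prove the proposition in Sections 4 and 5.

## 3. Proof of Theorems 1 and 2

The product of the factors $G$ over a period is
$$K=\frac{(1+\omega_1\nu_1)(1+\omega_2\nu_2)}{(1+\omega_1\nu_2)(1+\omega_2\nu_1)}=1+\frac{(\omega_2-\omega_1)(\nu_2-\nu_1)}{(1+\omega_1\nu_2)(1+\omega_2\nu_1)}>1 .$$
Choose $\varepsilon$ with $(1+\varepsilon)^4\le K$. For large $\lambda$ put
$$\lambda_n=K^n\lambda,\qquad J_n=\lambda_n^{1/10},\qquad \ell_0=1,\qquad \ell_{n+1}=K\ell_n+CJ_n .$$
Then $\ell_n\le C'K^n\lambda^{1/10}$, so $\ell_n/\lambda_n$ is small uniformly in $n$. Let $S_n=S(\nu_1,\lambda_n,\ell_n,J_n)$. Six applications of Proposition 3 give
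$$\|(1-\mathbf 1_{S_{n+1}})\mathcal F\mathbf 1_{S_n}\|\le C\lambda_n^{-1/210}.$$

For $\phi_0\in\operatorname{Ran}\mathbf 1_{S_0}$, define $\phi_{n+1}=\mathbf 1_{S_{n+1}}\mathcal F\phi_n$. Then
$$\|\mathcal F^{-n-1}\phi_{n+1}-\mathcal F^{-n}\phi_n\|\le C\lambda_n^{-1/210}\|\phi_0\|.\tag{8}$$
Summing gives $\|\mathcal F^n\phi_0-\phi_n\|\le C\lambda^{-1/210}\|\phi_0\|$ for all $n$. Taking $\lambda=k_2$ proves part 1 with $\nu=\nu_1$. Small $k$ are covered by enlarging $C$.

The sets $I_n=\{k:K^{n-1/2}\le k_2<K^{n+1/2}\}$ are pairwise disjoint. Define the closed subspace
$$\mathcal W=\{\phi:\ \|(1-\mathbf 1_{I_n})\mathcal F^n\phi\|\to0\text{ as }n\to\infty\}.$$
For $\phi,\phi'\in\mathcal W$ and $j\ne0$,
$$\langle\phi,\mathcal F^j\phi'\rangle=\lim_{n\to\infty}\langle\mathcal F^n\phi,\mathcal F^{n+j}\phi'\rangle=0.$$
So $\mathcal F$ is a bilateral shift on $\mathcal H_+=\bigoplus_{j\in\mathbb Z}\mathcal F^j\mathcal W$.

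Take $\lambda=K^N$ with $N$ large, so that $S_n\subset I_{n+N}$ for all $n$. By (8), the map $\phi_0\mapsto\mathcal F^{-N}\lim_n\mathcal F^{-n}\phi_n$ is an injective linear map from $\operatorname{Ran}\mathbf 1_{S_0}$ into $\mathcal W$. Since $\#S_0\to\infty$ as $N\to\infty$, we get $\dim\mathcal W=\infty$. This proves part 2.

If $u(0)\not\perp\mathcal H_+$, choose $j$ and a unit vector $\phi\in\mathcal W$ with $\langle\mathcal F^j\phi,u(0)\rangle\ne0$. Then
$$\|\mathbf 1_{I_{n+j}}u(nT)\|\ge|\langle\mathcal F^j\phi,u(0)\rangle|-o(1).$$
For $0<s<\frac12$, the $H^s$ norm is equivalent to the spectral Sobolev norm. Hence $\|u(nT)\|_{H^s}\ge c_sK^{sn}$.

By interpolation, propagators over time differences at most $T$ are uniformly bounded on these spaces, which gives the bound at all times. The case of larger $s$ follows by interpolating between $H^s$ and the conserved $L^2$ norm. The Sobolev norms of $u$ and $\psi$ are uniformly equivalent, so part 3 follows. ∎

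## 4. An adiabatic theorem across the separatrix

On $L^2(\mathbb T)$, with $\alpha_0\in\mathbb R$ and $m\geq0$, let
$$P=h(D_\theta-\alpha_0),\qquad \mathsf H=P^2+mW.$$
Define the action and the action operator by
$$j(E,m)=\frac1{2\pi}\int_{\mathbb T}(E-mW)_+^{1/2}\,d\theta,\qquad \mathcal J=j(\mathsf H,m).$$
For $m=0$ we have $\mathcal J=|P|$. The separatrix is the level $E=mW_*$. On it $j=j_*\sqrt m$, for a constant $j_*>0$.

**Lemma 4.** *Fix $c,m_{\max}>0$ and $0<j_0<j_1$. The following holds for small $h$, uniformly in $\alpha_0$. Let $m:[t_0,t_1]\to[0,m_{\max}]$ be smooth and monotone, with*
$$\Theta:=\sup|\dot m|+\int|\ddot m|\,dt\le h^{-1/20}.$$
*Suppose that $ih^2\partial_t\phi=c\mathsf H\phi$, $\|\phi\|=1$, and $\phi(t_0)\in\operatorname{Ran}\mathbf 1(\mathcal J\le j_0)$. Then*
$$\|\mathbf 1(\mathcal J>j_1)\phi(t_1)\|\le h^{1/21}.$$

**Proof.** We construct an energy threshold $E(m)$ that very little mass can cross upwards. Throughout, $\pm$ is the sign of $\dot m$.

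Put $\delta=h^{3/5}$. A *window state* at $(m,E)$ is a unit vector in $\operatorname{Ran}\mathbf 1(|\mathsf H-E|\le\delta)$.

For smooth real $X$, let $\mathcal G=\frac12(XP+PX)$ and $\mathcal V_X(w)=\langle w,\frac ih[\mathsf H,\mathcal G]w\rangle$. We use the virial identities
$$\begin{aligned}\mathcal V_X(w)&=2\int X'|Pw|^2-\int\big(mW'X+\tfrac{h^2}2X'''\big)|w|^2\\&=2\operatorname{Re}\langle X'w,P^2w\rangle-\int\big(mW'X-\tfrac{h^2}2X'''\big)|w|^2 .\end{aligned}\tag{9}$$
We also use the localization identity, valid for smooth real $\zeta$:
$$\operatorname{Re}\langle\zeta^2w,(\mathsf H-E)w\rangle=\|P(\zeta w)\|^2+\int(mW-E)|\zeta w|^2-h^2\|\zeta'w\|^2 .\tag{10}$$

**Step 1: admissible arcs.** Consider a $C^1$ arc $m\mapsto E(m)$ with $|E|+|E'|\le C$. Call it *admissible* if there is a smooth real $X$, with $|X|\le C$ and $|X'|\le Ch^{-1/2}$, such that all window states along the arc satisfy
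$$\pm\big(\langle w,Ww\rangle-E'(m)\big)+\eta\|Pw\|^2\le\mathcal V_X(w).\tag{11}$$
Here $C$ and $\eta>0$ are independent of $h$.

Fix a real $\chi\in C_c^\infty(-1,1)$ with $\int\chi^2=1$, and let $f(x)=\int_{-\infty}^x\chi^2$. Put
$$Z=\frac{\mathsf H-E(m)}\delta,\qquad \mathsf p(t)=\langle\phi,f(Z)\phi\rangle,\qquad w=\chi(Z)\phi .$$
We claim that $\mathsf p$ increases by at most $Ch^{1/10}$ along an admissible arc.

First, $\|\mathsf H\phi\|\le C$, since this norm changes at rate at most $|\dot m|W_*$. As forms on $H^2(\mathbb T)$,
$$[\mathsf H,[\mathsf H,W]]=-h^2\big(P^2W''+2PW''P+W''P^2\big)+2h^2mW'^2 .$$
The operator $\dot Z=\dot m(W-E')/\delta$ is bounded, and $W''\in L^\infty$. Therefore the function
$$F(\xi,r)=\langle\phi,e^{i(\xi/2+r)Z}\dot Ze^{i(\xi/2-r)Z}\phi\rangle$$
satisfies $|\partial_r^2F|\le C|\dot m|h^2\delta^{-3}$.

Write $\chi(x)=\int\hat\chi(\xi)e^{i\xi x}d\xi$. Duhamel's formula and Fourier inversion give
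$$\dot{\mathsf p}=\int\widehat{\chi^2}(\xi)\int_{-1/2}^{1/2}F(\xi,r\xi)\,dr\,d\xi,$$
$$\langle w,\dot Zw\rangle=\iint\hat\chi(\xi_1)\hat\chi(\xi_2)\,F\big(\xi_1+\xi_2,\tfrac{\xi_1-\xi_2}2\big)\,d\xi_1d\xi_2 .$$
Expand $F$ in its second variable at $0$. The constant terms in the two formulas agree, and the linear terms vanish by symmetry. With (11), which is homogeneous in $w$ once $E'$ is multiplied by $\|w\|^2$, we obtain
$$\dot{\mathsf p}\le\frac{|\dot m|}\delta\big(\mathcal V_X(w)-\eta\|Pw\|^2\big)+C|\dot m|h^2\delta^{-3}.\tag{12}$$

Next, $\partial_tw=-ich^{-2}\mathsf Hw+w_1$ with $\|w_1\|\le C|\dot m|/\delta$. Thus
$$\frac ch\mathcal V_X(w)=\frac d{dt}\langle w,\mathcal Gw\rangle-2\operatorname{Re}\langle w_1,\mathcal Gw\rangle,\qquad \|\mathcal Gw\|\le C(\|Pw\|+h^{1/2})\le C .$$
Multiply by $h|\dot m|/\delta$ and integrate by parts in time. This gives
$$\Big|\int\frac{|\dot m|}\delta\mathcal V_X(w)\,dt\Big|\le C\frac{\Theta h}\delta+C\frac{\Theta h}{\delta^2}\int|\dot m|\big(\|Pw\|+h^{1/2}\big)dt .$$
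Now use $\int|\dot m|\le m_{\max}$ and
$$C\Theta h\delta^{-2}\|Pw\|\le\eta\delta^{-1}\|Pw\|^2+C'\Theta^2h^2\delta^{-3}.$$
Since $h^2\delta^{-3}=h^{1/5}$, integrating (12) proves the claim.

**Step 2: away from the separatrix.** Call $(m,E)$ *regular* if $m\ge0$, $E>0$ and $E\ne mW_*$. On the regular set $j$ is $C^1$ and $\partial_Ej>0$. The classical average of $W$ is
$$W_{\rm cl}:=-\frac{\partial_mj}{\partial_Ej}=\frac{\int_{mW<E}W(E-mW)^{-1/2}}{\int_{mW<E}(E-mW)^{-1/2}}.$$

At a regular point, define on $\{mW\le E\}$
$$X(\theta)=(E-mW)^{-1/2}\int_0^\theta\frac{W-W_{\rm cl}}{2(E-mW)^{1/2}} .$$
It solves
$$2(E-mW)X'-mW'X=W-W_{\rm cl}.\tag{13}$$

If $E>mW_*$, the integral vanishes at $\theta=\pm\pi$, so $X\in C^1(\mathbb T)$. If $E<mW_*$, it vanishes at the turning points. Near a turning point, in the variable $v=E-mW\geq0$, we then have $X=\int_0^1F_1(vr)r^{-1/2}dr$ with $F_1$ smooth on one side of $0$. So $X$ is $C^1$ up to the turning points.

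Extend $X$ to a $C^1$ function on $\mathbb T$, and approximate it in $C^1$ by a smooth function. Given $\sigma'>0$, equation (13) now holds up to an error $\sigma'$ on a neighbourhood of $\{mW\le E\}$, for all nearby $(m,E)$. By (10), window states have mass $o(1)$ outside that neighbourhood as $h\to0$. The second line of (9) therefore gives
$$\big|\langle w,Ww\rangle-W_{\rm cl}-\mathcal V_X(w)\big|\le\sigma'+o(1).$$

Now fix $\sigma>0$, and consider a curve in a fixed compact set of regular points such that
$$\frac d{dm}\,j(E(m),m)=\pm\sigma .\tag{14}$$
Along it, $\pm(W_{\rm cl}-E')=-\sigma/\partial_Ej$. Choose $\sigma'$ and $\eta$ small, and use the multiplier $\pm X$. By compactness, the curve is a union of a bounded number of admissible arcs.

**Step 3: near the separatrix.** Let $m$ range over a fixed compact subset of $(0,\infty)$. Put
$$\Gamma=E-mW_*,\qquad y=\theta-\pi\in[-\pi,\pi],\qquad \widetilde W=W_*-W.$$
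Thus $\widetilde W=y^2$ for $|y|\le1$. We consider two cases, with $\Gamma_0$ small and $C_*$ large:

* (a) $h^{11/20}\le\rho^2\le\Gamma_0$ and $\rho^2\le|\Gamma|\le2\rho^2$;
* (b) $|\Gamma|\le2h^{11/20}$ and $\rho=C_*h^{1/2}$.

We claim that in either case there is a multiplier $X$, depending only on $\rho$, for which window states satisfy
$$\eta\rho+\eta\|Pw\|^2\le\langle w,\widetilde Ww\rangle+\mathcal V_X(w).\tag{15}$$

From now on fix an even $\zeta\in C_c^\infty(-\frac34,\frac34)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Take the Morawetz-type multiplier $X_0=\zeta(y)\arctan(y/\rho)$, and set
$$\mathcal P=\langle w,\widetilde Ww\rangle+\int\zeta(y)\Big(\frac{\rho}{\rho^2+y^2}|Pw|^2+y\arctan\frac y\rho\,|w|^2\Big).$$
A window state satisfies $\|Pw\|^2\le m\langle w,\widetilde Ww\rangle+|\Gamma|+\delta$. Combining this with the first line of (9), we get
$$\mathcal V_{X_0}(w)+C_1\langle w,\widetilde Ww\rangle\ge C^{-1}\mathcal P+\|Pw\|^2-C\big(|\Gamma|+\delta+h^2\rho^{-3}\big).\tag{16}$$

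We now bound $\mathcal P$ from below. Put $\zeta_\rho=\zeta(y/2\rho)$. The definition of $\mathcal P$ and the inequality $\rho^2\ge h$ give
$$\int_{|y|\ge\rho}|w|^2\le\frac{C\mathcal P}\rho,\qquad \|P(\zeta_\rho w)\|^2+\|y\zeta_\rho w\|^2+h^2\|\zeta_\rho'w\|^2\le C\rho\,\mathcal P.\tag{17}$$
The constants in (16) and (17) do not depend on $\Gamma_0$ or $C_*$.

In case (a), (10) and (17) give $\rho^2\|\zeta_\rho w\|^2\le C\rho\mathcal P+\delta$. Since $\delta=o(\rho^2)$ and $\|w\|=1$, it follows that $\mathcal P\ge\rho/C$. The last term of (16) has size at most $C(\sqrt{\Gamma_0}+o(1))\rho$. It is absorbed if $\Gamma_0$ is small.

In case (b), the uncertainty principle gives
$$h\|\zeta_\rho w\|^2\le\|P(\zeta_\rho w)\|^2+\|y\zeta_\rho w\|^2 .$$
By (17), $\mathcal P\ge\rho/(CC_*^2)$. The last term of (16) has size at most $C(C_*^{-4}+o(1))\rho$. It is absorbed if $C_*$ is large.

This proves (15) with $X=X_0/C_1$. Decreasing $\Gamma_0$ does not affect $\eta$.

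When $m$ increases, (15) is exactly (11) for an arc with $d\Gamma/dm=-\eta\rho$. Splitting the range of $|\Gamma|$ dyadically, we can therefore pass from $\Gamma=\Gamma_0$ to $\Gamma=-\Gamma_0$ along $O(\log(1/h))$ admissible arcs. Their total length in $m$ is $O(\sqrt{\Gamma_0}+h^{1/20})$.

**Step 4: the threshold.** Enlarge $m_{\max}$ so that $j_*\sqrt{m_{\max}}>j_1$. Take $\sigma<j_*/(2\sqrt{m_{\max}})$. We define $E$ on all of $[0,m_{\max}]$.

Suppose $m$ increases. Start at $m=0$ with $j=j_0+\sigma$, and follow (14) until $\Gamma=\Gamma_0$. For small $\sigma$ and $\Gamma_0$, this happens near $m=(j_0/j_*)^2$. Cross to $\Gamma=-\Gamma_0$ by Step 3, and then follow (14) again.

Suppose $m$ decreases. Start at $m_{\max}$ with $j=j_0+\sigma$, and follow (14) until $\Gamma=-\Gamma_0$. Jump up to $\Gamma=\Gamma_0$, which cannot increase $\mathsf p$. Then follow (14) again.

By the choice of $\sigma$, the parts governed by (14) stay in a compact set of regular points that is independent of $h$. The function $j$ is continuous. So for small $\sigma$, $\Gamma_0$ and $h$ we have
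$$j_0+\sigma\le j(E(m),m)\le j_1-\sigma\qquad\text{for all }m.$$
Hence $\mathsf p(t_0)=0$ and $\mathbf 1(\mathcal J>j_1)\le f(Z)$. Step 1 gives $\mathsf p(t_1)\le Ch^{1/10}\log(1/h)\le h^{2/21}$. ∎

## 5. Proof of Proposition 3

We construct approximate solutions. By unitarity and Duhamel's formula, the error of such a solution is at most the initial error plus the time integral of the $L^2$ norm of its residual.

### 5.1. Unfolding the box

The circles $x_i\in\{0,\pi\}$, which we call *edges*, cut $\mathbb T^2=[-\pi,\pi]^2$ into four open squares. Extend (3) to them by reflection. The potential becomes $V(t,|x_1|,|x_2|)$, and the vector potential becomes $B\mathbf A$, where
$$\mathbf A=\tfrac12\big(|x_1|\,d|x_2|-|x_2|\,d|x_1|\big).$$

For $x\in Q$ put
$$\mathcal Sv(x)=\sum_{\epsilon_1,\epsilon_2=\pm1}\epsilon_1\epsilon_2\,v(\epsilon_1x_1,\epsilon_2x_2).$$
If $v\in H^1(\mathbb T^2)$ is $H^2$ on each square, then $\mathcal Sv\in H^2\cap H^1_0(Q)$. Its residual is $\mathcal S$ applied to the residual of $v$, computed square by square.

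Also $\|\mathcal S\|\le2$, and $\mathcal S(e^{ik\cdot x}/2\pi)=-e_k$ for $k\in\mathbb N^2$. It is therefore enough to build approximate solutions of this regularity on $\mathbb T^2$.

### 5.2. Free stages

On the torus, the propagator of a free stage is diagonal in the basis $e_k$.

For the box, $B=0$ and $V=a\ddot ax_1^2/4$. Let $\bar V$ be the mean of $V$, and let $\tilde V$ be the mean-zero periodic primitive of $V-\bar V$ in $x_1$. Let $v$ solve the diagonal equation
$$i\partial_tv=(a^{-2}D_1^2+D_2^2+\bar V)v$$
with frequencies in $S$. These have $k_1\asymp\lambda$. The function $v+a^2\tilde V(2iD_1)^{-1}v$ differs from $v$ by $O(\lambda^{-1})\|v\|$ and has residual $O(\lambda^{-1})\|v\|$. This proves the first case.

### 5.3. Locked stages: a change of gauge

For the box, we now bring the unfolded operator to the form $H_0+R$. A bar denotes the average in $z$.

The form $\mathbf A$ has mean zero, and
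$$d\mathbf A=\Sigma\,d\theta\wedge dz,\qquad \Sigma=\operatorname{sgn}x_1\operatorname{sgn}x_2,$$
in the sense of distributions. Write $\vartheta=qx_1-px_2$, reduced to $[-\pi,\pi]$. Since $p$ and $q$ are odd, the Fourier series of the sign function gives
$$\bar\Sigma=\frac4{\pi^2pq}\sum_{n\text{ odd}}\frac{e^{in\vartheta}}{n^2}=\frac{\pi-2|\vartheta|}{\pi pq}=-\frac{\varsigma W'(\theta)}{\pi pq}.$$

Define $Y$ by $\partial_zY=\bar\Sigma-\Sigma$ and $\bar Y=0$. A closed form of mean zero is exact, so for some function $\Xi$,
$$\mathbf A=-\frac{\varsigma W_0}{\pi pq}\,dz+Y\,d\theta+d\Xi .$$

The edges are transverse to $\partial_z$. Hence $Y$ and $\Xi$ are Lipschitz and piecewise polynomial. Their breaks lie on the edges and on the circles $\theta=\pm\pi/2$, which contain the corners. The last formula shows that $\Xi$ is $C^{1,1}$ on each square.

Put $\beta=cb/2d$, so that $B=\varsigma\pi pq\beta$ by (5). Let $W_1$ be a periodic primitive of $W_0$. Substitute
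$$u=e^{i(B\Xi+\alpha\beta W_1)}v .$$
This factor preserves the regularity required in Section 5.1, and it equals $1$ at both ends of the stage. By (4), the Hamiltonian for $v$ is
$$c(\Pi-BY)^2+d(M+\beta W_0)^2+V+\dot B\Xi+\partial_t(\alpha\beta)W_1=H_0+R,$$
where
$$R=-cB(\Pi Y+Y\Pi)+V_1.$$
Here $V_1$ is real and Lipschitz. Since $\dot a$ is compactly supported in $(0,\tau)$,
$$\|V_1\|_{W^{1,\infty}}\le C(b+|\dot b|),\qquad \|Rv\|\le C(b+|\dot b|)\big(\|\Pi v\|+\|v\|\big).\tag{18}$$

Moving $\Pi$ to the right, we can write
$$R=Y_1\Pi+Y_0+\bar V_1,\qquad \bar Y_0=\bar Y_1=0 .\tag{19}$$
In the strip $|\theta|\le1$, the functions $Y_0,Y_1$ are piecewise polynomial, with breaks only on the edges and coefficients smooth in $t$.

For the torus, everything below applies with $R=0$.

### 5.4. Capture and release

Put $h=(p\nu_-+q)/J\asymp\lambda^{-1/10}$. Take a unit initial vector with frequencies in $S$, and decompose it as
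$$v=\sum_Me^{iMz}v_M(\theta).$$
We use $M$ also for the eigenvalues of $M$. The sum is finite, $M\asymp\lambda$, and initially $|h\Pi|\le1$.

All estimates for the individual $v_M$ will be uniform in $M$, so they can be summed by orthogonality. We write $O^*$ for bounds that hold up to powers of $\log\lambda$. Fix $1<j_1<j_2<j_3<1+\varepsilon$.

Put $\mu=\sqrt{Mb}$. Choose $t_1\asymp1/\log\lambda$ so that $\min_M\mu(t_1)=100/h$, and put $t_2=\tau-t_1$. For large $\lambda$, the function $a$ is constant on $[0,t_1]$ and on $[t_2,\tau]$.

On these two intervals, let $v$ solve $i\partial_tv=H_0v$ exactly. Up to a scalar phase, each $v_M$ solves the equation of Lemma 4, with $\alpha_0=\alpha M$ and $m=h^2\mu^2$. This $m$ is bounded and monotone, and $\Theta=O(\log^2\lambda)$. So, up to errors $h^{1/21}$:

* on $[0,t_1]$, the band $\mathcal J\le1$ is carried into $\mathcal J\le j_1$;
* on $[t_2,\tau]$, the band $\mathcal J\le j_3$ is carried into $\mathcal J\le1+\varepsilon$.

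On both intervals $\|\Pi v\|\le C/h$ and $b+|\dot b|=O^*(h^{-2}\lambda^{-1})$. By (18), the residual $Rv$ is $O^*(\lambda^{-7/10})$.

It remains to show that on $[t_1,t_2]$ the band $\mathcal J\le j_1$ is carried into $\mathcal J\le j_3$, with the same set of values of $M$.

### 5.5. Transport in the harmonic well

On $[t_1,t_2]$ we have $100/h\le\mu\le C\lambda^{1/2}$. All derivatives of $\log b$ are $O^*(1)$.

Put $y=\theta-\theta_0(t)$. For $|\theta|\le1$, substitute $v_M=e^{i\alpha M\theta}\tilde v$. This adds the potential $\dot\alpha M\theta$. Completing the square with (6), the equation $i\partial_tv_M=H_0v_M$ becomes
$$i\partial_t\tilde v=c(D_\theta^2+\mu^2y^2)\tilde v,$$
up to a real scalar term.

We use the standard scaling ansatz for a time-dependent oscillator [LR]. Set
$$\gamma=-\frac{\dot\mu}{8c\mu},\qquad \tilde\mu^2=\mu^2+\frac{\dot\gamma+4c\gamma^2}c,\qquad \gamma_2=-\frac{\dot{\tilde\mu}}{8c\tilde\mu},\qquad \gamma_1=\frac{\dot\theta_0}{2c}.$$
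Then $\tilde\mu/\mu-1$ and $\gamma_2-\gamma$ are $O^*(\mu^{-2})$, and so are their derivatives.

Let $\mathcal N=D_\xi^2+\xi^2$ on $L^2(\mathbb R)$, and let $\mathcal E_j=\operatorname{Ran}\mathbf 1(h\mathcal N\le4j)$. With the cutoff $\zeta$ of Section 4, define
$$v_M=e^{i\phi_M(t)+i\alpha M\theta+i\gamma_1y+i\gamma_2y^2}\,\zeta(y)\,\tilde\mu^{1/4}\,\Psi_M(t,\tilde\mu^{1/2}y),\tag{20}$$
where $\phi_M$ is a real phase and
$$i\partial_t\Psi_M=c\tilde\mu\,\mathcal N\Psi_M,\qquad \Psi_M\in\mathcal E_{j_2}.$$
By (6), $v_M$ is supported in $|\theta|<1$.

**Matching at $t_1$ and $t_2$.** At these times $\theta_0=\gamma_1=0$ and $m\ge10^4$. For $E\le m$ we have $j(E,m)=E/(4\sqrt m)$. So for $j\le5/4$, the band $\mathcal J\le j$ is the band $\mathsf H\le4j\sqrt m$, and its classically allowed region lies in $|\theta|<\frac14$.

On $|\theta|<1$, the factor $e^{i\alpha M\theta}$ conjugates $\mathsf H$ to the oscillator $h^2D^2+m\theta^2$. In the variable $\xi=\mu^{1/2}\theta$, this oscillator is $\sqrt m\,h\mathcal N$. Each of the two operators has $O(1/h)$ eigenfunctions in the band. By Agmon's estimate, these are $O(h^\infty)$ in $H^1(|\theta|\ge\frac12)$.

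Multiplying by $\zeta$ therefore turns the eigenfunctions of either operator into $O(h^\infty)$ quasimodes of the other. Under this identification, for $j<j'\le5/4$, the band $\mathcal J\le j$ lies in $\mathcal E_{j'}$ up to $O(h^\infty)$. Likewise $\mathcal E_j$ lies in the band $\mathcal J\le j'$ up to $O(h^\infty)$.

Formula (20) contains two further factors: $e^{i(\gamma_2/\mu)\xi^2}$ and the dilation by $(\tilde\mu/\mu)^{1/2}$. Each has the form $e^{ir\mathcal Q}$, with $r=O^*(h)$ and $\mathcal Q=\xi^2$ or $\xi D+D\xi$.

In the Hermite basis, $\mathcal Q$ is a band matrix whose entries in row $n$ are $O(n+1)$. Hence $\|[f(h\mathcal N),\mathcal Q]\|\le C$ for each $f\in C_c^\infty(\mathbb R)$. So these factors and their inverses carry $\mathcal E_j$ into $\mathcal E_{j'}$ up to $O^*(h)$.

Consequently, up to errors $O^*(h)$, every state with $\mathcal J\le j_1$ at time $t_1$ has the form (20), and (20) has $\mathcal J\le j_3$ at time $t_2$.

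**The residual.** Let $v=\sum e^{iMz}v_M$ with $v_M$ given by (20), and let $L=i\partial_t-H_0$. Since $\mathcal N\le5/h$ on $\mathcal E_{j_2}$, the variable $y$ has size $(h\mu)^{-1/2}$ and $\Pi$ has size $(\mu/h)^{1/2}$ on $v_M$. This gives
$$\|\Pi^nv\|\le C\lambda^{3n/10}\quad(n=0,1,2),\qquad \|byv\|\le C\lambda^{-1/5}.\tag{21}$$

Choose $\phi_M$ so that the scalar term in $Lv_M$ is $\bar V_1(t,\theta_0)$. Substituting (20) gives
$$Lv_M=\bar V_1(t,\theta_0)v_M+r_M,$$
$$r_M=\Big(\big[c(\tilde\mu^2-\mu^2)-\dot\gamma_2-4c\gamma_2^2\big]y^2-\dot\gamma_1y\Big)v_M+\text{cutoff terms}.$$

The cutoff terms are supported where $\xi^2\ge\tilde\mu/4>20/h$. By the decay of Hermite functions, they and their derivatives are $O(\lambda^{-\infty})$. The square bracket is $O^*(\mu^{-2})$, and $|\dot\gamma_1|\le Cb$. Thus $r=\sum e^{iMz}r_M$ satisfies
$$\|r\|=O^*(\lambda^{-1/5}),\qquad \|Lv\|+\|\Pi Lv\|=O^*(\lambda^{3/10}).\tag{22}$$

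It remains to cancel the terms $Y_n\Pi^nv$, $n=0,1$, coming from (19). Let $\tilde Y_n$ be the mean-zero primitive of $Y_n$ in $z$. In $|\theta|\le1$ it is continuous and piecewise polynomial, with breaks only on the edges. Put
$$f_n=(2id\,M)^{-1}\Pi^nv,\qquad v^\sharp=v+\tilde Y_0f_0+\tilde Y_1f_1 .$$
The function $v^\sharp$ has the regularity required in Section 5.1.

On the support of $v$, (6) gives
$$[L,\Pi]=-iM(\dot\alpha+2cb\theta)=-2icMby .$$
Together with (21) and (22), this yields
$$\|f_n\|+\|\Pi f_n\|+\|Lf_n\|=O^*(\lambda^{-1/5}).$$
On each square, the Leibniz rule gives
$$L(\tilde Y_nf_n)=2id\,Y_nMf_n+O_{L^2}\big(\|f_n\|+\|\Pi f_n\|+\|Lf_n\|\big),$$
and the first term is exactly $Y_n\Pi^nv$. By (18), $R(\tilde Y_nf_n)=O^*(\lambda^{-1/5})$. Therefore
$$(L-R)v^\sharp=r-\big(\bar V_1(t,\theta)-\bar V_1(t,\theta_0)\big)v+O^*(\lambda^{-1/5}).$$

By (18), the middle term is $O^*(\|byv\|)$. So $v^\sharp$ has residual $O^*(\lambda^{-1/5})$, and it differs from $v$ by $O^*(\lambda^{-1/5})$. This completes the analysis on $[t_1,t_2]$.

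### 5.6. Conclusion

Join the three time intervals, discarding the small out-of-band parts at $t_1$ and $t_2$. The total error is $O(h^{1/21})=O(\lambda^{-1/210})$.

Up to this error, the final state has the same set of values of $M$ as the initial state, and it satisfies $|h\Pi|\le1+\varepsilon$. Its frequencies therefore obey
$$|k_1-\nu_+k_2|\le(1+\varepsilon)J\,\frac{p\nu_++q}{p\nu_-+q}=(1+\varepsilon)J/G .$$
The second identity in (4), applied at both ends of the stage, gives $|k_2-G\lambda|\le G\ell+CJ$. Thus these frequencies lie in $S'$. This proves Proposition 3, and with it Theorems 1 and 2. ∎
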